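\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Nm}{\operatorname{N}}

\begin{document}

\title{Equal Rank Theta Lifts and Central $L$-values in $p$-adic Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the theta lift between unitary groups of equal rank in a family of congruence covers, where its nonvanishing is governed by a central $L$-value. For a definite unitary group of any rank and for any weight, we prove that this value is nonzero for 100\% of the tempered forms with root number $+1$, once they are twisted by a typical anticyclotomic character. The conductor of the character need only outgrow every power of the logarithm of the level. The level may run through the powers of any prime, or through the split primes. It follows that almost every tempered form has a nonvanishing twist, and is a twist of a theta lift.
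\end{abstract}

\maketitle

\section{Introduction}

In this paper we take the quantitative study of theta lifts in congruence towers to the point where the two members of the dual pair have the same size. Cossutta and Marshall \cite{CM} count the forms of level $p^k$ which are twists of lifts from a group in the stable range, where a theorem of Li \cite{Li} ensures that no lift vanishes. For unitary groups over $\Q$ in $n$ and $n'$ variables their count has order $p^{nn'k}$, which at $n'=n$ would be the order of the whole spectrum. When $n'=n$, however, a lift which is locally nonzero everywhere still vanishes if a certain central $L$-value does. The philosophy of Katz and Sarnak \cite{KaS} predicts that this happens with density zero. We shall prove a statement of this kind for every $n\ge2$.

Let $E\subset\C$ be an imaginary quadratic field, $V$ a positive definite Hermitian space over $E$ of dimension $n\geq 2$, and $G$ its unitary group, acting on the right. We write $[G]=G(\Q)\backslash G(\A)$ and $G_v=G(\Q_v)$, and likewise for other groups. Fix a Hecke character $\chi$ of $E$ whose restriction to $\A^\times$ is the $n$th power of the quadratic character of $E/\Q$. If $\pi$ is an automorphic representation of $G(\A)$, let $L(s,\pi)$ be its standard $L$-function twisted by $\chi^{-1}$. This has degree $2n$ over $\Q$, and its unramified factors are those of $L(s,\mathrm{BC}(\pi)\otimes\chi^{-1})$. Let $\epsilon(\pi)=\pm1$ be its root number.

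Fix an irreducible representation $\tau$ of $G(\R)$, a compact open subgroup $K=\prod K_v$ of $G(\A_f)$, and a lattice $L\subset V$ which is self-dual at the split primes. We consider levels $N\to\infty$ of two types:
\[
N=\begin{cases} p^k, \text{ where $p$ is any fixed prime}, & \text{case 1},\\
p, \text{ where $p$ runs over the primes which split in $E$}, & \text{case 2}.\end{cases}
\]
Put $K_p(N)=\{g\in G_p : L_p(g-1)\subset NL_p\}$ and $K(N)=K^pK_p(N)$. Let $\cA(N)$ be the $\tau$-isotypic subspace of $L^2([G])^{K(N)}$, and $D(N)\asymp N^{n^2}$ its dimension. Let $m(\pi,N)$ be the dimension of the $\pi$-isotypic part of $\cA(N)$, and let $\Pi(N)$ be the set of everywhere tempered $\pi$ with $m(\pi,N)>0$.

For a split prime $\ell$, let $X_\ell$ be the group of characters of $[U(1)]$ which are trivial on $1+\ell\Z_\ell$ and on the maximal compact subgroup of $U(1)_v$ for every place $v\neq\ell$. It has order $\asymp\ell$. We write $\pi\otimes\xi$ for the twist of $\pi$ by $\xi\circ\det$; for $\xi\in X_\ell$ this has the same root number as $\pi$. Let $X(Q)$ be the disjoint union of the $X_\ell$ with $Q<\ell\le 2Q$.

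\begin{theorem}
\label{main}
There are constants $B,C,\eta>0$ depending only on $n$ such that, uniformly for $(\log N)^B\le Q\le N^\eta$,
\[
\frac{1}{D(N)\,|X(Q)|}\sum_{\substack{\pi\in\Pi(N)\\ \epsilon(\pi)=1}} m(\pi,N)\,\#\{\xi\in X(Q): L(\tfrac12,\pi\otimes\xi)=0\}\le C\,\frac{\log\log N}{\log Q}+o(1).
\]
In particular, the left hand side tends to zero if $\log Q/\log\log N\to\infty$.
\end{theorem}

\begin{remark}
There is no condition on $\tau$ or $\chi_\infty$, so that the centre may be the only critical point, and there is no ordinarity hypothesis. The twist may be taken so small that it changes the size of the family and the conductors by a factor $N^{o(1)}$. We are not able to dispense with it, and the theorem says nothing about a fixed character such as $\xi=1$.
\end{remark}

\begin{remark}
By the endoscopic classification and \cite{Ca}, the temperedness hypothesis excludes only those $\pi$ whose Arthur parameter is not generic. The proof does not use these results.
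\end{remark}

\subsection{The Nonvanishing Problem for Twists}

It is conjectured that every tempered $\pi$ has at least one twist by a character of $[U(1)]$ with nonzero central value; see \cite{JZ} for this problem and its role in the work of Harris. For $n=1$ and $n=2$ there are much stronger theorems of Rohrlich \cite{Ro} and of Cornut and Vatsal \cite{CV}, and Jiang and Zhang \cite{JZ} prove the conjecture for quasi-split groups with $n\le4$. We obtain it for all $n$ outside a set of density zero.

\begin{cor}
\label{twist}
For all $\pi\in\Pi(N)$ outside a set on which $\sum m(\pi,N)=o(D(N))$, there is a character $\alpha$ of $[U(1)]$ of conductor $O((\log N)^B)$ with $L(\frac12,\pi\otimes\alpha)\ne0$.
\end{cor}

Following \cite{CM}, let $L^2_\theta\subset L^2([G])$ be generated by all twists of theta lifts, which we now take from Hermitian spaces of dimension $n$.

\begin{cor}
\label{span}
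The tempered part of $\cA(N)$ is contained in $L^2_\theta$, up to a subspace of dimension $o(D(N))$.
\end{cor}

We know of no published density one theorem for self-dual central values in arbitrary degree. For $GL_2$, mollification gives the proportion $1/2$ of Iwaniec and Sarnak \cite{IS}, and Xue \cite{Xu} has recently reached proportion one in level one by working modulo $2$. Michel, Ramakrishnan and Yang \cite{MRY} obtain quantitative nonvanishing on $U(2,1)\times U(1,1)$. In general rank, $p$-adic $L$-functions give nonvanishing twists under hypotheses on the weight and at $p$; see \cite{Ei,Ja,EK}.

The proof has two steps. The first is the method of Galois conjugation of Rohrlich \cite{Ro}, applied at prime conductor as in \cite{Ch}: one vanishing twist forces many others to vanish. The second shows that the average of $L(\frac12,\pi\otimes\xi)$ over a Galois orbit is nonzero for almost all $\pi$. This average is an eigenvalue of an operator whose kernel is the doubling Eisenstein series \cite{PSR}, and we prove that the operator is close to the identity in Hilbert--Schmidt norm. The point is that, as $N$ varies, the kernel consists of the values of one automorphic form at a set of Hecke points. The device of translating a fixed vector and applying mixing is familiar from the work of Michel and Venkatesh \cite{MV}.

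Section \ref{review} collects what we need about the theta lift and the doubling method. Section \ref{galois} contains the Galois argument, and reduces the results above to Proposition \ref{orbit}. That proposition is proven in section \ref{proof}.

\section{Review of the Theta Lift in Equal Rank}
\label{review}

Let $\bG$ be the unitary group of $V\oplus V^-$, and $i:G\times G\to\bG$ the natural embedding. Let $P$ be the stabiliser of the diagonal $\Delta\subset V\oplus V^-$. We write its Levi factor, the stabiliser of $\Delta$ and the antidiagonal, as $\{m(a):a\in GL_n(E)\}$, and the opposite unipotent radical as $U=\{u(X)\}$ with $X$ Hermitian, so that
\[
m(a)^{-1}u(X)m(a)=u(a^*Xa).
\]
As $V$ is anisotropic, $\bG(\Q)=P(\Q)\,i(G(\Q),1)$. Let $\bK=\prod\bK_v\subset\bG(\A_f)$ be the stabiliser of $L\oplus L$, and $G(\Z_v)$ that of $L_v$.

Let $I=\otimes I_v$ be the representation of $\bG(\A)$ unitarily induced from the character $\chi(\det a)$ of $P$. At infinity we take the vectors which are finite under $i(G(\R),G(\R))$. For $\Phi\in I$ and $y\in G(\A)$ we abbreviate $\Phi(i(y,1))$ to $\Phi(y)$, so that
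\begin{equation}
\label{double}
\Phi(i(g,g'))=\chi(\det g')\,\Phi(g'^{-1}g).
\end{equation}

\subsection{The Local Theory}

We form all Weil representations $\omega$ using the splitting over $G$ defined by $\chi$. We shall use the following facts.

\begin{itemize}
\item[(L1)] Restriction embeds $I_v$ in $L^2(G_v)$, and the $L^2$ norm is $\bG_v$-invariant. The image contains $C_c^\infty(G_v)$ if $v$ is finite, and all matrix coefficients of $G(\R)$ if $v=\infty$. (This holds because $G_v$ is an open orbit of full measure in $P_v\backslash\bG_v$.)

\item[(L2)] For each Hermitian space $W_v$ of dimension $n$, the matrix coefficients of $\omega$ on $G_v$ span a submodule $R(W_v)\subset I_v$. These submodules are irreducible and inequivalent, and $I_v$ is their orthogonal direct sum \cite{KS,LZ}. There is one summand if $v$ splits, and two at any other finite place.

\item[(L3)] Each irreducible $\pi_v$ has a nonzero local theta lift to exactly one such space $W_v(\pi_v)$ \cite{HKS,GI,Pa}.

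\item[(L4)] For $\Phi\in I_v$, the product of $\Phi$ and Harish-Chandra's function $\Xi$ is integrable on $G_v$ \cite{GI,Ya}. So $\pi_v(\Phi)=\int\Phi(y)\pi_v(y)^{-1}dy$ is defined for tempered $\pi_v$, and by (L3) it vanishes on the summands other than $R(W_v(\pi_v))$. On vectors fixed by a given open subgroup, the convergence is uniform in $\pi_v$ by \cite{CHH}.
\end{itemize}

For $y\in G(\A_f)$ put $H(y)=[\widehat L:\widehat L\cap\widehat Ly]$. Every $\Phi\in I$ satisfies $\Phi(y)\ll H(y)^{-n/2}$, and the spherical vector $\Phi^0_v$ at an unramified place has absolute value $H^{-n/2}$. The ideal generated by $\det y$ may be written uniquely as $\fa/\bar\fa$, with $\fa$ integral and prime to $\bar\fa$, and then $\Nm\fa\le H(y)$. The letter $\fa$ will always denote such an ideal. Let $G^\fa\subset G(\A_f)$ be the set of $y$ which give rise to $\fa$, and write $G^1$ when $\fa$ is trivial. Let $d(\fa)$ be the $n$-fold divisor function.

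\begin{lemma}
\label{height}
We have $\int_{G^\fa}H(y)^{-n}dy\ll d(\fa)/\Nm\fa$. When $\fa$ is trivial and $G(\Z_v)$ has volume $1$, the local factors of this integral are $1+O(v^{-2})$.
\end{lemma}

\begin{proof}
Each local factor is finite by (L1). At an unramified inert prime $H^{-n}dy$ is the $\bK_v$-invariant measure on $P_v\backslash\bG_v$, and so the factor is
\[
\frac{|(P\backslash\bG)(\mathbb F_v)|}{|G(\mathbb F_v)|}=\prod_{j=1}^n\frac{1+v^{1-2j}}{1-(-v)^{-j}}=1+O(v^{-2}).
\]
At a split prime we must count lattices in $\Q_v^n$, which we do according to their intersection with $\Z_v^n$. A lattice has at most $d_jv^{(n-1)j}$ sublattices or overlattices of index $v^j$, where $d_j=\binom{j+n-1}{n-1}$. If $v^e$ exactly divides $\Nm\fa$, the factor is therefore at most
\[
\sum_{j\ge0}d_jd_{j+e}v^{-2j-e}\le d_ev^{-e}(1+O(v^{-2})). \qedhere
\]
\end{proof}

\subsection{The Global Theory}

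For $\Phi\in I$, the Siegel Eisenstein series attached to the standard section through $\Phi$ is holomorphic at the centre \cite{Ta}. We call its value there $\cE(x,\Phi)$. For a global Hermitian space $W$ of dimension $n$, put $R(W)=\otimes R(W_v)$. Let $\cT_W$ be the space of functions $g\mapsto\theta(\omega(g)\phi)$ on $[G]$, where $\theta$ is the theta distribution and $\phi_\infty$ is a polynomial in the Fock model. Such vectors are dense, so a copy of $\pi$ lifts nontrivially to $U(W)$ if and only if $\pi$ occurs in $\cT_W$.

\begin{itemize}
\item[(G1)] The spaces $W_v(\pi_v)$ are the completions of a global space $W(\pi)$ if and only if $\epsilon(\pi)=1$. This is the product over all places of the epsilon dichotomy \cite{HKS,GI,Pa}.

\item[(G2)] The global intertwining operator $M$ at the centre is the identity on $R(W)$. Indeed, $M$ is a scalar on $R(W)$ by (L2), we have $\cE(\cdot,M\Phi)=\cE(\cdot,\Phi)$, and $\cE$ is nonzero on $R(W)$ by the Siegel--Weil formula \cite{Ic,GQT}.

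\item[(G3)] Let $T(\Phi)$ be the operator on $L^2([G])$ with kernel $\frac12\chi(\det g')^{-1}\cE(i(g,g'),\Phi)$. If $\pi$ is tempered and $L(\frac12,\pi)=0$, then $T(\Phi)$ annihilates $\pi$. This follows from the basic identity and unramified calculation of \cite{PSR,Li}, together with (L4).

\item[(G4)] Suppose that $W(\pi)=W$, and that $\pi$ has no nonzero lift to a smaller space in the Witt tower of $W$. Then $\pi$ lifts nontrivially to $U(W)$ if and only if $L(\frac12,\pi)\ne0$ \cite{Ya}.
\end{itemize}

Let $\Pi_W(N)$ be the set of $\pi\in\Pi(N)$ with $W(\pi)=W$. At an inert prime where all data are unramified, $W_v(\pi_v)$ has a self-dual lattice, because $\pi_v(\Phi^0_v)\ne0$. Hence only finitely many $W$ occur, and we fix one of them from now on.

A character $\xi\in X_\ell$ is trivial at all nonsplit places, so $W(\pi\otimes\xi)=W(\pi)$. If $\ell$ is large, $\ell\ne p$, and $\xi$ is ramified at $\ell$, then (G4) applies to $\pi\otimes\xi$. This is because the cuspidal support of $(\pi\otimes\xi)_\ell$ consists of ramified characters, while that of a lift from $GL_{n'}(\Q_\ell)$ with $n'<n$ contains an unramified one.

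\section{Galois Conjugation of Theta Lifts}
\label{galois}

\subsection{Rationality of the Theta Kernel}

Because $G(\Q)$ is dense in $G(\R)$, an automorphic form is determined by its restriction to $G(\A_f)$. We let $\Aut(\C/E)$ act on forms through the values of this restriction. It preserves the $\tau$-isotypic forms, since $\tau$ is defined over $E$. The next statement is in the spirit of the rationality theorems of Shimura \cite{Sh} and Harris \cite{Ha}.

\begin{lemma}
\label{rational}
There is a finitely generated field $F_0\supset E$ such that $\cT_W$ is stable under $\Aut(\C/F_0)$.
\end{lemma}

\begin{proof}
The complex structure which defines the Fock model makes $(V\otimes W)_\R$, modulo a lattice, into an abelian variety $A$ with a symmetric ample bundle $\mathcal L$. We have $\mathrm{End}_E(V)\subset\mathrm{End}(A)\otimes\Q$. By \cite{Mu}, the finite part $\omega_f$ of the Weil representation may be identified with $\varinjlim_m H^0(A,[m]^*\mathcal L)$, the finite adelic Heisenberg group acting as the theta group of the tower. The functionals $\phi\mapsto\theta(\phi_\infty\otimes\phi)$ become the linear functionals $\lambda$ of finite jets at the origin. So $\cT_W$ is spanned by the functions $\theta_{\lambda,\phi}(g)=\lambda(\omega(g)\phi)$ on $G(\A_f)$.

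Choose $F_0$ over which $A$, its endomorphisms, and $\mathcal L$ with a rigidification at the origin are defined. Then $\sigma\in\Aut(\C/F_0)$ acts semilinearly on $\omega_f$, and we need only consider those $\lambda$ which commute with all such $\sigma$. The action of $\sigma$ normalises the Heisenberg group, and it preserves the symmetric section because it commutes with $[-1]$. On the Tate module $(V\otimes W)(\A_f)$ it commutes with $G(\A_f)$. By Schur's lemma we have $\sigma\omega(g)\sigma^{-1}=c_\sigma(g)\omega(g)$ for scalars $c_\sigma(g)$, and therefore
\[
\theta_{\lambda,\phi}^\sigma=c_\sigma\,\theta_{\lambda,\sigma\phi}.
\]

It remains to arrange that $c_\sigma=1$. Let $\lambda_0$ be evaluation at the origin. Each $\theta_{\lambda_0,\phi}$ transforms on the left under $G(\Q)$ by a power of $\det$, and is invariant on the right under an open subgroup. Its values therefore lie in a finitely generated field, and finitely many of these functions have no common zero. We enlarge $F_0$ so that their values, and the corresponding $\phi$, are rational over $F_0$.
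\end{proof}

Let $k_0$ be the algebraic closure of $\Q$ in $F_0$, which is a number field. If $\pi\in\Pi(N)$, then $\pi_f$ has at most $D(N)$ conjugates under $\Aut(\C/E)$. Its Hecke traces therefore generate, together with $k_0$, a number field $k_\pi$ of degree $O(D(N))$. Every automorphism of $\overline\Q/k_\pi$ extends to one of $\C/F_0$. Lemma \ref{rational} and (G4) now show that, for $\pi\in\Pi_W(N)$ and $\xi\in X_\ell$ as at the end of section \ref{review},
\begin{equation}
\label{conj}
L(\tfrac12,\pi\otimes\xi)=0\iff L(\tfrac12,\pi\otimes\xi^\sigma)=0,\qquad \sigma\in\mathrm{Gal}(\overline\Q/k_\pi).
\end{equation}

\subsection{Good Primes and Orbits}

From now on $C$ denotes constants depending only on $n$, which may vary from line to line. Put $z=(\log N)^{B_0}$, where $B_0$ is large in terms of $n$ and $B$ is large in terms of $B_0$. All $o(1)$ terms are uniform in $Q$ and in the split prime $\ell\in(Q,2Q]$.

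Write $X_\ell=X_\ell'\times X_\ell''$, where the prime factors of $|X_\ell'|$ are at most $z$ and those of $|X_\ell''|$ exceed $z$. The dual group $T_\ell$ of $X_\ell$ is an extension of a fixed finite group by the quotient of $\mathbb F_\ell^\times$ by the roots of unity of $E$. Hence $X''_\ell$ is cyclic, and its elements have distinct restrictions to $\Z_\ell^\times$. By an \emph{orbit} we mean a set
\[
\cO=\{\xi'\xi'':\xi''\text{ generates }X_\ell''\},\qquad \xi'\in X'_\ell.
\]
The orbits cover all but a proportion $O(\log Q/z)$ of $X_\ell$.

If $\fa$ is prime to $\ell$, let $[\fa]\in T_\ell$ be the class of an idele of norm one with ideal $\fa/\bar\fa$ and trivial component at $\ell$. We call $\ell$ \emph{good} if $|X'_\ell|\le Q^{1/20}$, and if $X_\ell''$ is nontrivial on $[\fa]$ whenever $1<\Nm\fa\le Q^{1/5}$. Orbits at good primes have size $\gg Q^{9/10}$, and consist of characters ramified at $\ell$.

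\begin{lemma}
\label{good}
The proportion of split primes $\ell\in(Q,2Q]$ which are not good is at most $C\log z/\log Q+o(1)$. If $\cO$ is an orbit at a good prime, and $w(\fa)=|\cO|^{-1}\sum_{\xi\in\cO}\bar\xi([\fa])$, then
\begin{equation}
\label{tail}
\sum_{\substack{1<\Nm\fa\le N^{C}\\ (\fa,\ell)=1}}|w(\fa)|^2\,\frac{d(\fa)}{\Nm\fa}=o(1).
\end{equation}
\end{lemma}

\begin{proof}
By the Brun--Titchmarsh inequality, the logarithm of the $z$-smooth part of $\ell-1$ has average $O(\log z)$. This deals with the first condition. If the first condition holds and the second fails for $\fa$, then $[\fa]$ has order at most $Q^{1/20}$. A fixed power of $\fa/\bar\fa$ has a generator $b$ of norm one, which is not a root of unity, and $\ell$ must divide the numerator of the norm of $b^j-1$ for some $j\ll Q^{1/20}$. This allows only $O(Q^{1/5+1/10}\log Q)$ primes in all.

For (\ref{tail}), we claim that a class in $T_\ell$ contains $O(1+Y/\ell)$ ideals with $\Nm\fa\le Y$. Fix $\fa_0$ in the class. For every $\fa$ in the class, $(\fa/\bar\fa)(\fa_0/\bar\fa_0)^{-1}$ has a generator $b(\fa)\equiv1\pmod\ell$ lying on the unit circle. If $\fa\neq\fa'$ then $b(\fa)/b(\fa')-1$ is a nonzero element of $\ell(\bar\fa\fa')^{-1}$. Hence $|b(\fa)-b(\fa')|\ge\ell/Y$, which proves the claim.

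It follows that $\sum1/\Nm\fa\ll Q^{-1/10}\log N$, where the sum is over the ideals in (\ref{tail}) on whose class $X_\ell''$ is trivial. For all other ideals we have $w(\fa)\ll\log Q/z$. Since $\sum_{\Nm\fa\le N^C}d(\fa)^2/\Nm\fa\ll(\log N)^C$, Cauchy--Schwarz bounds the left hand side of (\ref{tail}) by $O((\log N)^C(Q^{-1/20}+z^{-2}))$.
\end{proof}

\subsection{Reduction to Nonvanishing on an Orbit}

The analytic part of the proof is the following statement.

\begin{prop}
\label{orbit}
Let $\cO$ be an orbit at a good prime. The sum of $m(\pi,N)$ over those $\pi\in\Pi_W(N)$ for which $L(\frac12,\pi\otimes\xi)=0$ for every $\xi\in\cO$ is $o(D(N))$, uniformly in $\cO$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi\in\Pi_W(N)$. The Dirichlet characters which belong to the maximal abelian subfield of $k_\pi$ form a group of order $O(D(N))$. Let $\mathcal B_\pi$ be the set of primes which occur as the largest prime factor of the conductor of one of them. Filtering the group by this largest prime factor shows that $|\mathcal B_\pi|\ll\log N$. The number of $\ell\le2Q$ for which $\ell-1$ is divisible by a prime $r\in\mathcal B_\pi$ with $r>z$ is therefore $O(Q\log N/z)=o(Q/\log Q)$.

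For every other $\ell$ we have $k_\pi\cap\Q(\mu_{|X_\ell|})\subset\Q(\mu_{|X'_\ell|})$, and so the members of an orbit are conjugate over $k_\pi$. If $\ell$ is also good, then (\ref{conj}) shows that $L(\frac12,\pi\otimes\xi)$ vanishes on all of an orbit or on none of it. The pairs $(\pi,\xi)$ of the first kind have density $o(1)$ by Proposition \ref{orbit}. The remaining primes are accounted for by Lemma \ref{good}, and we finish by summing over $W$ using (G1).
\end{proof}

\begin{proof}[Proof of the corollaries]
Take $Q=(\log N)^B$, so that good primes exist. If $\epsilon(\pi)=1$, both corollaries follow from Proposition \ref{orbit} and (G4).

The signature of $W_\infty(\tau)$ counts the positive and negative entries in the parameter of $\tau$ twisted by $\chi_\infty^{-1}$ \cite{Pa}, and these entries are distinct half-integers. We may therefore choose $t$ so that twisting $\tau$ by $\det^t$ changes exactly one sign. Let $\nu$ be a character of $[U(1)]$ with $\nu_\infty(x)=x^t$, which is trivial at the finite nonsplit places and ramified only at one auxiliary split prime. By (G1) we have $\epsilon(\pi\otimes\nu)=-\epsilon(\pi)$ for all $\pi\in\Pi(N)$. The case $\epsilon(\pi)=-1$ follows by applying the first case to $\pi\otimes\nu$.
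\end{proof}

\section{Application of the Doubling Kernel}
\label{proof}

We now prove Proposition \ref{orbit}. Normalise the measure on $G(\A)$ so that $G(\R)$ and each factor of $K(N)$ have volume $1$. Norms of operators are Hilbert--Schmidt norms unless we say otherwise. Let $R(h)$ be the operator with kernel $\sum_{\gamma\in G(\Q)}h(g'^{-1}\gamma g)$.

The functions $h$ which we use are supported in a fixed compact set, and at $p$ in $K_p(N/c)$ for a fixed $c$. When $N$ is large the sum over $\gamma$ then has at most one nonzero term, so that $\|R(h)\|^2=\vol([G])\|h\|_2^2$. If $e_\tau$ is $\dim\tau$ times the character of $\tau$, then $R(e_\tau\otimes1_{K(N)})$ is the projection onto $\cA(N)$. In particular $D(N)=\vol([G])(\dim\tau)^2$.

\subsection{The Choice of Section}

Fix $\varepsilon>0$. We shall choose a vector $\Phi=e_\tau\otimes\Phi^p\otimes\Phi_p\in R(W)$ which does not depend on $N$. Implied constants may depend on it.

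Let $S$ be a finite set of primes other than $p$, containing all those at which some datum is ramified. For $v\notin S\cup\{p\}$ take $\Phi_v=\Phi_v^0$. For $v\in S$ let $\Phi_v$ be the projection of $1_{K_v}$ to $R(W_v)$. It has norm at most $1$, and $\pi_v(\Phi_v)=\pi_v(1_{K_v})$ for all $\pi\in\Pi_W(N)$ by (L4).

Let $h^p$ be the product of the $1_{K_v}$ for $v\notin S\cup\{p\}$, and of the restriction of $\otimes_{v\in S}\Phi_v$ to a compact bi-$K$-invariant set. By Lemma \ref{height} and (L4), we may take $S$ and then this compact set so large that
\begin{equation}
\label{approx}
\|\Phi^p1_{G^1}-h^p\|_2\le\varepsilon,
\end{equation}
and so that $\pi(h^p)-\pi(1_{K^p})$ has operator norm at most $\varepsilon$ for all $\pi\in\Pi_W(N)$.

At $p$ we shall use an element $t_N=m(\alpha)$, where $\alpha\in(E\otimes\Q_p)^\times$ is a scalar with $|\alpha\bar\alpha|_p\asymp N$. For $\Psi\in I$ define
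\[
\Psi^{(N)}(x)=c_N^{-1}\Psi(xt_N),
\]
where $c_N$ is the factor by which $\Psi$ transforms on the left under $t_N$. Thus $|c_N|\asymp N^{n^2/2}$ and $\Psi_p^{(N)}(u(X))=\Psi_p(u(\alpha\bar\alpha X))$. Note that $t_N$ commutes with every $i(g,g)$.

\emph{Case 1.} We treat the two parities of $k$ separately. Fix a large $k_0\equiv k\pmod 2$ and put $\alpha=p^{(k_0-k)/2}$. The Cayley transform identifies $K_p(p^k)$, as a subset of $P_p\backslash\bG_p$, with $u(p^{k-k_0}\Lambda)$ for a lattice $\Lambda$ of Hermitian matrices. If $\Psi\in I_p$ restricts to $1_\Lambda$ on $U_p$, it follows that $\Psi^{(N)}=1_{K_p(N)}$ on $G_p$.

If $p$ splits we take $\Phi_p=\Psi$. Otherwise we decompose the Fourier transform of $1_\Lambda$. Up to a null set, its support is the union of two open sets, given by the two classes of nondegenerate Hermitian matrices. Restricting to large compact open subsets of these gives
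\[
\Psi=\Phi_p+\Phi_p^-+r,\qquad \|\Phi_p\|\le\|\Psi\|,\qquad \|r\|\le\varepsilon\|\Psi\|,
\]
where all three terms have compact support on $U_p$. In a Schr\"odinger model of the doubled Weil representation attached to $W_p$, the group $U_p$ acts by characters indexed by the Gram matrices of $n$-tuples in $W_p$. Each summand of $I_p$ is therefore killed by the Fourier multipliers supported on one of the two classes. With the right labelling we get $\Phi_p\in R(W_p)$ and $\Phi_p^-\perp R(W_p)$. Whether or not $p$ splits, we put $h_p=\Phi_p^{(N)}$, which is supported in some $K_p(N/c)$.

\emph{Case 2.} Let $\alpha=(p^{-1},1)$, $\Phi_p=\Phi^0_p$ and $h_p=1_{K_p(N)}$. The function $\Phi_p^{(N)}$ equals $1$ on $K_p(N)$, and by (L1) its squared norm is $p^{-n^2}|(P\backslash\bG)(\mathbb F_p)|=1+O(1/p)$. Hence
\begin{equation}
\label{case2}
\|\Phi_p^{(N)}-h_p\|_2^2\ll1/N.
\end{equation}

In both cases put $h_N=e_\tau\otimes h^p\otimes h_p$, and let $\cA_W\subset\cA(N)$ be the part belonging to $\Pi_W(N)$. The dilate of $\Phi_p^-$ annihilates $\cA_W$ by (L4), and the dilate of $r$ contributes an operator of norm at most $\varepsilon D(N)^{1/2}$. We conclude that for large $N$,
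\begin{equation}
\label{identity}
\|(R(h_N)-1)|_{\cA_W}\|\le2\varepsilon D(N)^{1/2}.
\end{equation}

For $\xi\in\cO$, let $\Phi_\xi$ be obtained from $\Phi$ by replacing $\Phi_\ell^0$ with $\xi_\ell(\det y)1_{K_\ell}(y)$. Define
\[
T=|\cO|^{-1}\sum_{\xi\in\cO}\xi^{-1}\circ T(\Phi_\xi^{(N)})\circ\xi,
\]
where $\xi$ acts as multiplication by $\xi\circ\det$. By (G3), $T$ annihilates every $\pi$ counted in Proposition \ref{orbit}. We shall prove that
\begin{equation}
\label{goal}
\|T-R(h_N)\|\le(\varepsilon+o(1))D(N)^{1/2}.
\end{equation}
Together with (\ref{identity}), this shows that the kernel of $T$ on $\cA_W$ has dimension at most $(3\varepsilon+o(1))^2D(N)$. As $\varepsilon$ is arbitrary, the proposition follows.

\subsection{The Eisenstein Series in the Cusp}

Let $A^+$ be the set of real diagonal elements $m(a)$ with $a_1\ge\dots\ge a_n\ge1$. By reduction theory, $\bG(\A)=\bG(\Q)A^+\Omega$ for a compact set $\Omega$. Each $x\in[\bG]$ defines a Hermitian lattice of rank $2n$, and we let $a_1(x)\ge\dots\ge a_n(x)$ be the reciprocals of its first $n$ successive minima over $E$. These functions are right $\bK$-invariant, and $a_j(x)\asymp a_j$ if $x\in m(a)\Omega$. If moreover $a_n$ is large, the vectors realising the first $n$ minima span $\Delta$. So an element of $\bG(\Q)$ which moves a point with large $a_n$ into $A^+\Omega$ is unique modulo $P(\Q)$.

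The volume of $[\bG]$ is dominated by $\delta(a)^{-1}d^\times a$, where $\delta(a)=\prod a_j^{2(2n-2j+1)}$, and
\[
(a_1\cdots a_n)^{2n}\delta(a)^{-1}=\prod_{j<n}(a_j/a_{j+1})^{-2j(n-j)}\le(a_n/a_1)^2.
\]
If we define $F=(a_1\cdots a_n)^na_n^{-1}a_1^{1/4}$ on $[\bG]$, it follows that for $Y\ge2$,
\begin{equation}
\label{integrals}
\int_{a_1>Y}F^2\,dx\ll Y^{-1},\qquad \int_{a_1\le Y}\big((a_1\cdots a_n)^{2n}+F^2\big)\,dx\ll\log Y.
\end{equation}

\begin{lemma}
\label{cusp}
For fixed $\Psi\in R(W)$ and $x\in A^+\Omega$, we have $\cE(x,\Psi)=2\Psi(x)+O(F(x))$.
\end{lemma}

\begin{proof}
An automorphic form concentrated on the Borel subgroup is bounded on a Siegel set by the sum of its exponents, times $\delta^{1/2}$ and a power of the logarithm \cite[I.4.1]{MW}. We measure exponents in powers of $|a_j|_E=a_j^2$. That of $\Psi$ is $\lambda$, where $\lambda_j=j-(n+1)/2$.

The constant term $\cE_P$ is a sum over Bruhat cells indexed by $0\le e\le n$. The exponents of the $e$th term are the shuffles of $(\lambda_1,\dots,\lambda_e)$ and $(\lambda_1,\dots,\lambda_{n-e})$. The partial sums of $\lambda$ are $-j(n-j)/2$, and $j(n-j)$ is subadditive, so every partial sum of a shuffle is at most the corresponding one of $\lambda$. Hence $\cE$ and its derivatives are $O((a_1\cdots a_n)^na_1^{1/4})$.

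The roots in the unipotent radical of $P$ are at least $a_n^2$ on $A^+$, so integration by parts gives $\cE-\cE_P\ll F$ \cite[I.2.10]{MW}. For $0<e<n$ the total sum of a shuffle is $-e(n-e)\le-1$, while that of $\lambda$ is $0$. The same bound for automorphic forms, applied on the Levi factor, shows that these cells together contribute $O(F)$. The two extreme cells contribute $\Psi+M\Psi$, which equals $2\Psi$ by (G2).
\end{proof}

We next control the dependence on $\xi$. A power of $\ell$ may be lost in the pointwise bound, but not in the mean square.

\begin{lemma}
\label{twisted}
Let $\Psi=\sum_{\xi\in\cO}b_\xi\Phi_\xi$ with $|b_\xi|=|\cO|^{-1}$. Then
\begin{gather}
\label{point}
\cE(x,\Psi)=2\Psi(x)+O(\ell^CF(x)),\qquad x\in A^+\Omega,\\
\label{mean}
\int_{a_1\le Y}|\cE(x,\Psi)|^2dx\ll|\cO|^{-1}\log(\ell Y).
\end{gather}
The same holds for any fixed Archimedean derivative of $\Psi$.
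\end{lemma}

\begin{proof}
Realise $I_\ell$ on the chart $M_n(\Q_\ell)\supset G_\ell$ of the Grassmannian. A unipotent subgroup of $\bG_\ell=GL_{2n}(\Q_\ell)$ then acts by translations. The component of $\Phi_\xi$ at $\ell$ becomes $f_\xi=\xi_\ell(\det)1_{GL_n(\Z_\ell)}$, and the spherical vector becomes
\[
f_0(y)=\kappa\int_{GL_n(\Q_\ell)}1_{M_n(\Z_\ell)}(a)\,1_{M_n(\Z_\ell)}(ay)\,|\det a|^nd^\times a,\qquad\kappa=\prod_{j=1}^n(1-\ell^{-j}).
\]
This formula shows that $\widehat{f_0}=\kappa$ on $GL_n(\Z_\ell)$.

As $\xi_\ell$ is ramified, equivariance under $GL_n(\Z_\ell)$ shows that $\widehat{f_\xi}$ is supported on $\ell^{-1}GL_n(\Z_\ell)$ and has constant modulus there. The modulus is $\ell^{-n^2/2}$ by Parseval. Let $f_1(y)=\ell^{n^2/2}f_0(y/\ell)$, which is a translate of $f_0$ under $\bG_\ell$ up to a scalar of modulus $1$. Comparing Fourier transforms gives
\[
f_\xi=\kappa^{-1}\ell^{n^2/2}f_\xi*f_1.
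\]
Therefore $\Phi_\xi=J_\xi\Phi$, where $J_\xi$ is a combination of $O(\ell^{n^2})$ right translations with bounded coefficients. Each translation changes the $a_j$ by a factor of at most $\ell$. The bound on $\widehat{f_\xi}$ shows that $J_\xi$ has operator norm at most $\kappa^{-1}$ in every unitary representation.

If $a_n(x)$ exceeds a large multiple of $\ell^2$, the translates of $x$ lie in $P(\Q)A^+\Omega$, and (\ref{point}) follows from Lemma \ref{cusp}. Otherwise the same lemma shows that $\cE(x,\Psi)$ and $\Psi(x)$ are both $O(\ell^CF(x))$.

For (\ref{mean}), note that on the set $a_1\le Y$ the function $\cE(\cdot,\Phi_\xi)$ agrees with $J_\xi$ applied to $\cE(\cdot,\Phi)1_{a_1\le\ell Y}$. Its squared norm on this set is therefore $O(\log\ell Y)$, by Lemma \ref{cusp} and (\ref{integrals}). As $\xi$ varies, these functions transform under $i(K_\ell,1)$ by distinct characters, and so they are orthogonal.
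\end{proof}

\subsection{The Error Term}

Let $\bK'\subset\bK$ be a fixed open subgroup of product form which fixes $\Phi$, with $\bK'_v=\bK_v$ wherever $\Phi_v$ is spherical. Let $\bK''\subset\bK'$ consist of the elements which are congruent modulo $\ell$ to some $i(u,u)$. It fixes every $\Phi_\xi$, and its image under $\det$ has bounded index in $\det\bK$. Let $\Omega_\infty$ be a fixed compact neighbourhood of $1$ in $\bG(\R)$.

\begin{lemma}
\label{hecke}
Let $\varphi\ge0$ be a function on $[\bG]$, let $x_0$ lie in a fixed compact set, and let $\mathrm{Av}(\varphi)$ be the average of $\varphi(x_0\,i(u,1)\,t_N\,y)$ over $u\in G(\Z_p)$ and $y\in\Omega_\infty$.
\begin{itemize}
\item[(a)] If $\varphi$ is $\bK'$-invariant, then $\mathrm{Av}(\varphi)\ll\int\varphi$.
\item[(b)] If $\varphi$ is $\bK''$-invariant, then $\mathrm{Av}(\varphi)\ll\int\varphi+\ell^CN^{-\eta_0}\sup\varphi$, where $\eta_0>0$ depends only on $n$.
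\end{itemize}
\end{lemma}

\begin{proof}
Up to bounded index, the stabiliser of the coset $t_N\bK'_p$ in $\bK_p$ consists of the elements which preserve $\Delta$ modulo $N$, and its stabiliser in $G(\Z_p)$ is $K_p(N)$. Both orbits of the coset thus have size $\asymp N^{n^2}$. By positivity, we may replace $i(u,1)$ with a general element of $\bK_p$ at the cost of a constant.

After also averaging over the prime to $p$ part of $\bK'$ or $\bK''$, we obtain
\[
\mathrm{Av}(\varphi)\ll\int_{[\bG]}\varphi(xt_N)\rho(x)\,dx
\]
for a $\bK_p$-invariant probability density $\rho$. In (a) we have $\rho\ll1$, which gives the result.

In (b) we have $\rho\ll\ell^C$, but the projection of $\rho$ to the functions of $\det x$ is still bounded. It contributes $O(\int\varphi)$. By strong approximation, the orthogonal complement of these functions has no nonzero vector fixed by the derived group of $\bG_p$. This group has rank at least $2$, so Oh's theorem \cite{Oh} bounds the matrix coefficients of $\bK'_p$-fixed unit vectors at $t_N$ by $O(N^{-\eta_0})$, uniformly in $p$ (compare \cite{COU}).
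\end{proof}

Let $g$ and $g'$ run over a relatively compact fundamental domain for $[G]$, and put
\[
x=i(g,g')t_N,\qquad \Psi=|\cO|^{-1}\sum_{\xi\in\cO}\bar\xi(\det gg'^{-1})\Phi_\xi.
\]
The kernel of $T$ is $\frac12\chi(\det g')^{-1}c_N^{-1}\cE(x,\Psi)$. Choose $\beta\in\bG(\Q)$, depending measurably on $(g,g')$, with $\beta x\in A^+\Omega$. Let $Y=Q^{C_1}$, and let $T_0$ be the operator with kernel
\[
1_{a_1(x)>Y}\;\chi(\det g')^{-1}c_N^{-1}\Psi(\beta x).
\]
We claim that if $C_1$ is large and then $\eta$ is small, both in terms of $n$, we have
\begin{equation}
\label{error}
\|T-T_0\|^2=o(D(N)).
\end{equation}

Since $\vol([G])\asymp|c_N|^2\asymp D(N)$, we must show that
\[
|\tfrac12\cE(x,\Psi)-1_{a_1(x)>Y}\Psi(\beta x)|^2
\]
has average $o(1)$. It is enough to bound the average over each coset $gG(\Z_p)$. The vector $\Psi$ is constant on such a coset, because the characters $\xi$ are unramified at $p$.

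Where $a_1(x)>Y$, the integrand is $O(\ell^CF^2)$ by (\ref{point}). The $a_j$ change by bounded factors under $\Omega_\infty$, so Lemma \ref{hecke}(a) and (\ref{integrals}) bound this part by $O(\ell^CY^{-1})$.

Where $a_1(x)\le Y$, Sobolev's inequality bounds the integrand by a constant times $\int_{\Omega_\infty}\varphi(xy)dy$. Here $\varphi$ is the sum of $|\cE(\cdot,\Psi')|^21_{a_1\ll Y}$ over a fixed finite set of derivatives $\Psi'$ of $\Psi$. Lemmas \ref{twisted} and \ref{hecke}(b) bound this part by
\[
O\big(|\cO|^{-1}\log(\ell Y)+(\ell Y)^CN^{-\eta_0}\big).
\]
As $|\cO|\gg Q^{9/10}$ and $Q\le N^\eta$, this proves (\ref{error}). We may also assume that $Y\le N^{1/3}$.

\subsection{The Main Term}

Write $\beta\in P(\Q)\,i(\gamma,1)$, and put $y=y(g,g')=g'^{-1}\gamma g$. For fixed $g'$, the map $g\mapsto y$ is a measure preserving injection of $[G]$ into $G(\A)$. Let $\fa$ be the ideal attached to $y$. By (\ref{double}), the kernel of $T_0$ is
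\[
1_{a_1(x)>Y}\;w(\fa)\,1_{K_\ell}(y_\ell)\,\Phi^{(N)}(y).
\]
We need two observations about $y$.

First, the covolume of $\Delta$ in the lattice defined by $\beta x$ is bounded above, because $\beta x\in A^+\Omega$. This covolume equals $H(y)$ up to a factor $N^{O(1)}$ coming from $t_N$. Hence $H(y)\le N^C$.

Second, suppose that $y_0=g'^{-1}\gamma_0g$ lies in the support of $h_N$ for some $\gamma_0\in G(\Q)$. Then $t_N^{-1}i(y_0,1)t_N$ lies in a fixed compact set, so that $i(\gamma_0,1)x=i(g',g')i(y_0,1)t_N$ lies within bounded distance of $t_N$. All its $a_j$ are then $\asymp N^{1/2}$, and its first $n$ minima span $\Delta$. It follows that $a_1(x)>Y$ and $y=y_0$. The kernel of $R(h_N)$ is therefore $h_N(y)$.

These observations show that the kernel of $T_0-R(h_N)$ is bounded by $|f(y)|$, where
\[
f(y)=1_{H(y)\le N^C}\,w(\fa)\,1_{K_\ell}(y_\ell)\,\Phi^{(N)}(y)-h_N(y).
\]
Consequently
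\[
\|T_0-R(h_N)\|\le\vol([G])^{1/2}\|f\|_2=D(N)^{1/2}\|f\|_2/\dim\tau.
\]

We now replace $\Phi_p^{(N)}$ with $h_p$ in $f$. In case 1 this changes nothing. In case 2, (\ref{case2}) and Lemma \ref{height} show that it changes $f$ by $O((\log N)^CN^{-1/2})$ in norm. The function $h_p$ has norm at most $1$ and is supported in $G(\Z_p)$.

On $G^1$ we have $w=1$, and so this part of $f$ has norm at most $\varepsilon\dim\tau$ by (\ref{approx}). By Lemma \ref{height}, the squared norm of the remaining part is bounded by a constant times the sum (\ref{tail}), which is $o(1)$. Therefore
\[
\|T_0-R(h_N)\|\le(\varepsilon+o(1))D(N)^{1/2}.
\]
Combining this with (\ref{error}) gives (\ref{goal}), which finishes the proof of Proposition \ref{orbit} and of Theorem \ref{main}.

\end{document}
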